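\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\title{A subvolume law for gapped two-dimensional\\
spin systems with dipolar and\\ other power-law interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a spectral gap above a non-degenerate ground state excludes
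volume-law entanglement in two-dimensional spin systems whose pair
interactions have a smooth kernel decaying like $r^{-\alpha}$, for every
$\alpha>2$. This is the whole range of summable power laws, and it contains
the dipolar case $\alpha=3$. For couplings without any regularity the same
holds when $\alpha>3$. The entropy of an arbitrary region $A$ is at most
$C|A|^{1-\kappa}|\partial A|^{\kappa}$, with $C$ and $\kappa>0$ independent
of the system size. The long-range part need not be small, and we assume
neither translation invariance nor a gapped path to a simpler system.

The proof deforms a ground state slowly in space and compares the energy of
the deformation with the gap. We show that the long-range part of this energy
is controlled by fluctuations of block observables. These fluctuations are in
turn suppressed by adding a positive operator to the Hamiltonian, whose norm
may be large but whose ground state expectation is small.

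\medskip
\noindent\textbf{Keywords.} Entanglement entropy, spectral gap, long-range
interactions, dipolar spin systems, subvolume law.

\medskip
\noindent\textbf{AMS Mathematics Subject Classification (2020).}
81P42; 81V70; 82B10; 82B20.
\end{abstract}

\section{Introduction}

A generic state of a quantum lattice system has entanglement entropy
proportional to the volume. Ground states protected by a spectral gap are
expected to be far less entangled, and much of the numerical and conceptual
work on gapped matter relies on this expectation \cite{ECP}. The usual
heuristic argument is that only spins near the boundary of a region interact
with its complement. It does not apply to arrays of polar molecules, magnetic
atoms or resonantly coupled Rydberg atoms, where the interaction decays like
$r^{-3}$ and is often the dominant term in the Hamiltonian \cite{D}. This
raises the question whether a gap restricts the entanglement of such planar
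systems at all.

In this paper we show that it does. For pair interactions on $\Z^2$ with a
smooth kernel of order $r^{-\alpha}$, $\alpha>2$, a gap above a
non-degenerate ground state implies that the entropy of a square of side $L$
is at most of order $L^{2-\kappa}$ for some $\kappa>0$. In particular the
entropy density vanishes. We do not prove the area law, which would be the
bound with $\kappa=1$.

For chains with finite-range interactions the area law is due to Hastings
\cite{H}, and Kuwahara and Saito \cite{KS} extended it to power laws. In two
dimensions, Anshu, Arad and Gosset obtained first a subvolume law \cite{AAG1}
and then a nearly linear bound \cite{AAG2} for frustration-free Hamiltonians
with a local gap. Recently the two-dimensional area law was derived from the
global gap alone, for interactions of finite range \cite{O}. Results on power
laws in dimension $d\geq2$ have needed further hypotheses. Gong et al.\
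\cite{GFBG} assume $\alpha>2d+2$ and a gapped path to a state that already
obeys the area law. Kim and Kuwahara \cite{KK} treat $\alpha<d$ with Kac
normalisation, so that each individual coupling tends to zero as the system
grows. For dipolar interactions of fixed strength in the plane we know of no
earlier bound below the volume law that uses only the gap.

Our starting point is the method of nested filters from the first stage of the
proof in \cite{O}. One applies positive operators on a family of concentric
squares to the ground state, each raised to a small power, and maximises the
norm of the result. The maximiser is a slowly varying deformation of the
ground state. If its energy is smaller than the gap, it has a large overlap
with the ground state, and this yields an entropy inequality. For power laws
the energy estimate breaks down. On the scale $\ell$ a pair at distance $r$ is
deformed by an amount of order $r/\ell$, so that summing the norms of the pair
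terms gives a cost of order
\[
\ell^2\sum_{0<|z|\leq\ell}|z|^{-\alpha}(|z|/\ell)^2\;\approx\;\ell^{4-\alpha}
\qquad(\alpha<4).
\]
The same divergence allows continuous symmetries to be broken in the plane
for $2<\alpha<4$ \cite{KP}.

We remove it in two steps. First we write the interaction as a sum of squares
of block observables, and we bound the cost of each square by the fluctuations
of parts of the block. The difficulty here is that a block is cut by many
filters which do not commute. In a gapped ground state a block of side $r$
has fluctuations of order $r$, whereas its norm is of order $r^2$
\cite{KAAV}; this suppression is also the mechanism behind \cite{KK}. It gains
exactly the two powers between $\alpha=4$ and $\alpha=2$. However, the
fluctuations have to be bounded in the deformed state, and there the gap gives
no such control, since a state of energy of order one may contain a large
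domain of a competing phase. In the second step we therefore add the operator
that bounds the error to the Hamiltonian, and deform the ground state of the
sum. The added operator dominates both the original error and its own. Because
it is positive and has a small expectation in the original ground state, the
variational principle suffices to compare the two Hamiltonians.

The paper is organised as follows. Section~\ref{sec:frame} fixes the notation
and introduces the class of interactions. Section~\ref{sec:main} states the
subvolume law and derives it from a bound on conditional entropies,
Theorem~\ref{thm:screen}. Section~\ref{sec:filter} contains the central energy
estimate, Proposition~\ref{prop:energy}. Both are proved in
Section~\ref{sec:proofs}. Appendix~\ref{app:examples} shows that power laws
belong to our class, and Appendix~\ref{app:var} supplies two variance bounds.

\section{The mathematical framework}\label{sec:frame}

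\subsection{The lattice and the entropy}

Let $\Lambda\subset\Z^2$ be an arbitrary finite set, with a copy of $\C^q$ at
each site. We write $|x|$ for the maximum norm. A \emph{box of side $r$} is a
translate of $\{1,\ldots,r\}^2$ in $\Z^2$. For $Y\subset\Z^2$ let $\A_Y$ be
the algebra of operators acting on the sites in $Y\cap\Lambda$. Traces and
ranks of elements of $\A_Y$ refer to the Hilbert space of these sites. By
$|\partial Y|$ we denote the number of nearest-neighbour edges of $\Z^2$ with
exactly one endpoint in $Y$.

For a unit vector $\psi$ we write $\langle O\rangle_\psi:=\langle\psi,O\psi
\rangle$. Let $p_i$ be the non-zero eigenvalues of its reduced state on
$Y\cap\Lambda$. We set
\[
S_\psi(Y):=-\sum_ip_i\log p_i\,,\qquad
\mathcal V_\psi(Y):=\sum_ip_i\big(\log p_i+S_\psi(Y)\big)^2\,.
\]
We use two standard facts. For disjoint $X,Y$ one has
$|S_\psi(X)-S_\psi(Y)|\leq S_\psi(X\cup Y)\leq S_\psi(X)+S_\psi(Y)$
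\cite{AL}. By strong subadditivity \cite{LR},
\begin{equation}\label{eq:ssa}
S_\psi(Y')-S_\psi(Y'\setminus X)\leq S_\psi(Y)-S_\psi(Y\setminus X)
\qquad\text{for }X\subset Y\subset Y'.
\end{equation}

\subsection{Collective interactions}

A \emph{one-body sum on $U\subset\Z^2$} is an operator
$F=\sum_{x\in U\cap\Lambda}o_x$ with self-adjoint $o_x\in\A_{\{x\}}$. It is
\emph{normalised} if $\|o_x\|\leq1$ for all $x$. Its restriction $F_Y$ is the
sum of the terms with $x\in Y$.

\begin{definition}[\bf Collective interactions]
A collective interaction of exponent $\alpha$ and strength $J$ is a finite or
countable sum
\[
W=\sum_n\lambda_nF_n^2\,,\qquad\lambda_n\in\R,
\]
where $F_n$ is a normalised one-body sum on a box $Q_n$ of side
$r_n\in\{1,2,4,\ldots\}$, and
\begin{equation}\label{eq:coll}
\sum_{n:\ r_n=r,\ x\in Q_n}|\lambda_n|\leq Jr^{-\alpha}
\qquad\text{for all $r$ and all $x\in\Z^2$.}
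\end{equation}
\end{definition}

Sums over $r$ always run over powers of two. A box of side $r$ contains a
point of $r\Z^2$, so \eqref{eq:coll} implies
\begin{equation}\label{eq:count}
\sum_{n:\ r_n=r,\ Q_n\subset U}|\lambda_n|\leq Jr^{-\alpha}\,|U\cap r\Z^2|
\qquad\text{for all }U\subset\Z^2.
\end{equation}
In particular, for a box $Y$ of side $L$, the boxes $Q_n$ of side $r$ that
meet both $Y$ and its complement have total weight
\begin{equation}\label{eq:cross}
\sum|\lambda_n|\leq C_0\,J\,r^{-\alpha}(1+L/r)
\end{equation}
with a numerical constant $C_0$. A finite sum of collective interactions is
collective, and so are the usual pair interactions.

\begin{lemma}\label{lem:examples}
Let $\alpha>2$. The following are collective interactions of exponent
$\alpha$, with a strength depending only on $J$, $q$ and the exponents.
\begin{enumerate}
\item[\rm(a)] $\sum_{x\neq y}w(x-y)\,o_xo'_y$, where
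$o_x,o_x'\in\A_{\{x\}}$ are self-adjoint of norm at most one, and
$w\in C^3(\R^2\setminus\{0\},\R)$ satisfies
$|\partial^\mu w(z)|\leq J|z|^{-\alpha-|\mu|}$ for all derivatives of order
$|\mu|\leq3$.
\item[\rm(b)] $\sum_{x\neq y}h_{xy}$ with arbitrary self-adjoint
$h_{xy}\in\A_{\{x,y\}}$ satisfying $\|h_{xy}\|\leq J|x-y|^{-\alpha'}$ for some
$\alpha'>\alpha+1$.
\end{enumerate}
\end{lemma}

\noindent This is proved in Appendix~\ref{app:examples}.

\section{The subvolume law}\label{sec:main}

We consider Hamiltonians $H=H_0+W$ subject to the following conditions.

\bigskip
\noindent{\bf (A1) Assumptions on the interaction.}\\{\em
$H_0=\sum_Zh_Z$, where $Z$ runs over the subsets of $\Lambda$ of diameter at
most $R$, $R\geq1$ is an integer, and $h_Z\in\A_Z$ is self-adjoint with
$\|h_Z\|\leq J$. The operator $W$ is a collective interaction of exponent
$\alpha>2$ and strength $J$.}

\bigskip
\noindent{\bf (A2) Assumption on the spectrum.}\\{\em
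The lowest eigenvalue $E$ of $H$ is simple, with normalised eigenvector
$\Omega$, and all other eigenvalues are at least $E+\gamma$, where
$\gamma>0$.}

\bigskip
For example, by Lemma~\ref{lem:examples}\,(a), the dipolar Hamiltonian
\[
H=H_0+\sum_{x\neq y}g_xg_y\,
\frac{\vec S_x\cdot\vec S_y-3(\vec S_x\cdot e_{xy})(\vec S_y\cdot e_{xy})}
{\|x-y\|_2^3}\,,\qquad e_{xy}:=\frac{x-y}{\|x-y\|_2}\,,
\]
satisfies (A1) for any bounded real moments $g_x$, and so do its Ising and XY
versions.

From now on all constants depend only on $q,R,J,\alpha,\gamma$, unless we
indicate otherwise, and $C$ may change from line to line. We abbreviate
$S:=S_\Omega$. Since \eqref{eq:coll} becomes weaker when $\alpha$ decreases,
we may and will assume
\[
\alpha=2+\beta\qquad\text{with}\qquad0<\beta\leq\tfrac12\,.
\]

\begin{theorem}[\bf Subvolume law]\label{thm:main}
Assume (A1) and (A2). There are constants $C$ and $\kappa>0$ such that
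\[
S(A)\leq C\,|A|^{1-\kappa}\,|\partial A|^{\kappa}
\qquad\text{for all }A\subset\Lambda .
\]
\end{theorem}

\begin{remark}\rm
\begin{enumerate}
\item[(a)] The constants do not depend on $\Lambda$. Hence the bound passes to
every thermodynamic limit of uniformly gapped ground states, and every such
limit has entropy density zero.
\item[(b)] The gap is assumed for $H$ only. We do not use a gap for $H_0$,
which may be zero, or for any truncation or restriction of $H$.
\item[(c)] The exponent $\kappa$ produced by the proof is small and depends on
$J/\gamma$. We do not expect it to be optimal.
\end{enumerate}
\end{remark}

A generic state on a box of side $L$ requires a bond dimension exponential in
$L^2$ when it is written as a matrix product state. Under our assumptions a
smaller power suffices.

\begin{corollary}\label{cor:mps}
Assume (A1) and (A2), let $\Lambda$ be a box of side $L$ ordered row by row,
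and let $0<\eta\leq1$. Then $\Omega$ is within norm distance $\eta$ of a
matrix product vector of bond dimension at most
$\exp\big(C(L^{2-\kappa}+L^{3/2}/\eta)\big)$.
\end{corollary}

The proof is given at the end of Appendix~\ref{app:var}.
Theorem~\ref{thm:main} follows from the next statement. It says that, up to a
small error, a box loses half of its entropy when one conditions on a
surrounding annulus of comparable size.

\begin{theorem}[\bf Screening of entropy]\label{thm:screen}
Assume (A1) and (A2). There are an odd integer $k\geq3$ and a constant $C$
such that for every box $X$ of side $\ell\geq1$, with $X^+$ the concentric box
of side $k\ell$,
\[
S(X^+)-S(X^+\setminus X)\leq\tfrac12S(X)+C\,\ell^{\,2-\beta/4}\,.
\]
\end{theorem}

\noindent For finite-range interactions a bound of this form was proved in
\cite[Section~3]{O}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\sigma(\ell)$ be the supremum of $S(X)/\ell^2$ over the boxes $X$ of side
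$\ell$. Since $X^+\setminus X$ is a union of $k^2-1$ such boxes,
Theorem~\ref{thm:screen} and subadditivity give
\[
\sigma(k\ell)\leq\Big(1-\frac1{2k^2}\Big)\sigma(\ell)+C\ell^{-\beta/4}\,,
\qquad\sigma(1)\leq\log q\,.
\]
Choose $0<\kappa_0\leq\beta/4$ with $k^{-\kappa_0}>1-1/(2k^2)$. By induction,
$\sigma(\ell)\leq C\ell^{-\kappa_0}$ whenever $\ell$ is a power of $k$.

Let $A\neq\emptyset$ and tile $\Z^2$ by boxes $T$ of such a side $\ell$. Let
$b_T$ be the number of boundary edges of $A$ with both endpoints in $T$. Join
each ordered pair of points of $T$ by the path that runs first horizontally
and then vertically. Every edge lies on at most $\ell^3/2$ of these paths.
Hence $|T\cap A|\,|T\setminus A|\leq b_T\ell^3/2$, and so
\[
\min\{|T\cap A|,|T\setminus A|\}\leq\ell\,b_T\,.
\]
If $|T\cap A|\leq\ell^2/2$, then $S(T\cap A)\leq\ell b_T\log q$. For the other
tiles, of which there are at most $2|A|/\ell^2$, we have
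$S(T\cap A)\leq S(T)+S(T\setminus A)\leq\sigma(\ell)\ell^2+\ell b_T\log q$.
Summing over the tiles,
\[
S(A)\leq C\big(\ell^{-\kappa_0}|A|+\ell\,|\partial A|\big)\,.
\]
The number $(4|A|/|\partial A|)^{1/(1+\kappa_0)}$ is at least one. Choosing
$\ell$ within a factor $k$ of it proves the claim with
$\kappa=\kappa_0/(1+\kappa_0)$.
\end{proof}

\section{Filtered ground states}\label{sec:filter}

Let $K$ and $\ell$ be positive integers and $m:=K\ell$. For $j=1,\ldots,m$
we define concentric squares and weights by
\[
d_j:=\ell+jR\,,\qquad Y_j:=\{x\in\Z^2:|x|\leq d_j\}\,,\qquad
a_j:=\frac{c}{\ell+j}\,,
\]
where $c$ is fixed by the condition $\sum_ja_j=2$. Then
\begin{equation}\label{eq:weights}
c\leq\frac{2}{\log(1+K/2)}\,,\qquad a_j\leq\frac{cR}{d_j}\,,\qquad
\sum_jd_ja_j^2\leq2cR\,.
\end{equation}
Thus $c$ is small for large $K$, uniformly in $\ell$.

\begin{definition}[\bf Adapted filters]
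A filter on $Y_j$ is a positive invertible operator $\tau_j\in\A_{Y_j}$. It is
adapted to a unit vector $\psi$ if $\tau_j$ and the reduced state $\rho_j$ of
$\psi$ on $Y_j$ have a joint orthonormal eigenbasis in which their respective
eigenvalues $\nu_i$ and $p_i$ satisfy
\begin{equation}\label{eq:adapted}
\nu_i>\nu_{i'}\quad\Longrightarrow\quad\nu_i\,p_{i'}\leq\nu_{i'}\,p_i\,.
\end{equation}
\end{definition}

For filters $\tau=(\tau_1,\ldots,\tau_m)$ and $s\in[0,1]$ we put
\[
M_s(\tau):=\tau_m^{sa_m}\cdots\tau_1^{sa_1}\,.
\]
The following proposition provides a vector $\Phi$ that stays near $\Omega$
under all adapted filters, however large their condition numbers are.

\begin{proposition}[\bf Stability under adapted filters]\label{prop:energy}
Assume (A1) and (A2). There are constants $K$, $\ell_0$ and $J'$ such that for
every $\ell\geq\ell_0$ there is a self-adjoint operator $H'$ with the
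following properties.
\begin{enumerate}
\item[\rm(i)] $H'$ is the sum of $H_0$, of one-site terms, and of a collective
interaction of exponent $\alpha$ and strength $J'$.
\item[\rm(ii)] $H'$ has a non-degenerate normalised ground state $\Phi$ with a
gap of at least $\gamma/2$.
\item[\rm(iii)] Let $s\in[0,1]$ and suppose that the filters
$\tau_1,\ldots,\tau_m$ are adapted to
$\psi:=M_s(\tau)\Phi/\|M_s(\tau)\Phi\|$. Then
\[
\|\psi-\langle\Omega,\psi\rangle\Omega\|\leq\tfrac14\,.
\]
In particular this holds for $\psi=\Phi$.
\end{enumerate}
\end{proposition}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Conjugation by adapted filters}

In this subsection $\psi$ is any unit vector, the filters $\tau_j$ are adapted
to $\psi$, and $\langle\cdot\rangle:=\langle\cdot\rangle_\psi$. We fix
$s\in[0,1]$, write $L_j:=\tau_j^{sa_j}$ and $M:=L_m\cdots L_1$, and study
\[
\delta(O):=\Re\,\langle MOM^{-1}-O\rangle\,.
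\]
Since $L_j$ commutes with $\rho_j$,
\begin{equation}\label{eq:peel}
\langle L_jOL_j^{-1}\rangle=\langle O\rangle\qquad\text{for }O\in\A_{Y_j}\,.
\end{equation}
For a finite-range term crossing a single cut, such errors are estimated in
\cite{O} by the three-lines theorem. We need a version for many cuts, in which
operator norms are replaced by fluctuations and no dimension appears.

\begin{lemma}\label{lem:tube}
Let $j\leq l$, and let $F\in\A_{Y_j}$ and $F'\in\A_{Y_l^c}$ be self-adjoint.
For $z=(z_j,\ldots,z_l)\in\C^{l-j+1}$ set
\[
F(z):=\tau_l^{z_l}\cdots\tau_j^{z_j}\,F\,\tau_j^{-z_j}\cdots\tau_l^{-z_l}\,,
\qquad f(z):=\langle F(z)F'\rangle\,.
\]
Then $f(-\bar z)=\overline{f(z)}$, and
\[
|f(z)|\leq\sqrt2\,\|F\psi\|\,\|F'\psi\|\qquad\text{whenever}\quad
\sum_i|\Re z_i|\leq\tfrac12\,.
\]
\end{lemma}

\begin{proof}
The operator $F(z)$ commutes with $F'$ and satisfies $F(z)^*=F(-\bar z)$. This
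gives the symmetry, and also $|f(z)|\leq\|F'\psi\|\,\|F(z)\psi\|$.

Suppose that $\Re z_b=\frac12$ for one index $b$ and that all other real parts
vanish. For $O\in\A_{Y_i}$, conjugation by an imaginary power of $\tau_i$
preserves self-adjointness and the number $\|O\psi\|^2=\tr(\rho_iO^*O)$. Hence
$\|F(z)\psi\|=\|\tau_b^{1/2}O\tau_b^{-1/2}\psi\|$ for a self-adjoint
$O\in\A_{Y_b}$ with $\|O\psi\|=\|F\psi\|$. In the joint eigenbasis of $\tau_b$
and $\rho_b$, condition \eqref{eq:adapted} yields
\[
\|\tau_b^{1/2}O\tau_b^{-1/2}\psi\|^2
=\sum_{i,i'}|O_{ii'}|^2\,\frac{\nu_i}{\nu_{i'}}\,p_{i'}
\leq\sum_{i,i'}|O_{ii'}|^2(p_i+p_{i'})=2\|F\psi\|^2\,.
\]
By the symmetry, the claimed bound therefore holds whenever $\Re z$ is a
vertex of the polytope $\{\xi:\sum_i|\xi_i|\leq\frac12\}$. Now $f$ is a finite
linear combination of exponentials of real linear forms in $z$, so it is
bounded when $\Re z$ is bounded. By the three-lines theorem the sublevel sets
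of $\xi\mapsto\sup_{\Re z=\xi}|f(z)|$ are convex. The bound thus extends to
the whole polytope.
\end{proof}

Put $Y_0:=\emptyset$ and $Y_{m+1}:=\Z^2$, and call $D_j:=Y_j\setminus Y_{j-1}$
the $j$th \emph{shell}. For $U\subset\Z^2$ let $I(U)$ be the interval of those
$j\in\{1,\ldots,m\}$ for which $U$ meets both $Y_j$ and $Y_j^c$, and set
$\theta(U):=\sum_{j\in I(U)}a_j$. For a one-body sum $F$ on $U$ we define the
positive operator
\[
G_U(F):=\sum_{j\in I(U)}a_j\big(F_{Y_j}^2+F_{Y_j^c}^2\big)\,.
\]

\begin{lemma}\label{lem:delta}
Assume that $a_j\leq\frac14$ for all $j$.
\begin{enumerate}
\item[\rm(a)] If $O$ is supported in one shell, then $\delta(O)=0$.
\item[\rm(b)] If $F\in\A_{D_j}$ and $F'\in\A_{D_{j+1}}$ are self-adjoint, then
$|\delta(FF')|\leq100\,a_j^2\|F\|\|F'\|$.
\item[\rm(c)] If $F$ is a one-body sum on $U$ and
$\theta(U)\leq\frac1{40}$, then
\[
|\delta(F^2)|\leq100\,\theta(U)\,\langle G_U(F)\rangle\qquad\text{and}\qquad
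|\delta(G_U(F))|\leq\tfrac12\langle G_U(F)\rangle\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
An operator in $\A_{D_i}$ commutes with $L_j$ for $j<i$. The factors with
$j\geq i$ are removed by \eqref{eq:peel}, starting from $j=m$. This
proves (a).

For $j\leq l$ define a bilinear form on $\A_{Y_j}\times\A_{Y_l^c}$ by
\[
g_{j,l}(F,F'):=\langle L_l\cdots L_j\,F\,L_j^{-1}\cdots L_l^{-1}\,F'\rangle
-\langle FF'\rangle\,,
\]
and let $g_{j,l}:=0$ for $j>l$. The argument for (a) shows that
\begin{equation}\label{eq:pair}
\delta(FF')=\Re\,g_{i,i'}(F,F')\qquad\text{for }F\in\A_{D_i},\
F'\in\A_{D_{i'+1}},\ i\leq i'.
\end{equation}
This form depends on the shells of both factors, which prevents us from
summing over the sites of a block. We therefore pass to the second differences
\[
c_{j,l}:=g_{j,l}-g_{j+1,l}-g_{j,l-1}+g_{j+1,l-1}\,.
\]
They are again defined on $\A_{Y_j}\times\A_{Y_l^c}$, and by telescoping
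\begin{equation}\label{eq:tele}
g_{i,i'}=\sum_{i\leq j\leq l\leq i'}c_{j,l}\,.
\end{equation}
We claim that for self-adjoint $F\in\A_{Y_j}$ and $F'\in\A_{Y_l^c}$,
\begin{equation}\label{eq:cbound}
|\Re\,c_{j,l}(F,F')|\leq100\,a_ja_l\,\|F\psi\|\,\|F'\psi\|
\qquad\text{if }a_j+\cdots+a_l\leq\tfrac14\,.
\end{equation}
Let $f$ be as in Lemma~\ref{lem:tube}. For $j<l$, the number $c_{j,l}(F,F')$
is the integral of $\partial_{z_j}\partial_{z_l}f$ over
$[0,sa_j]\times[0,sa_l]$, with the other variables fixed at $z_i=sa_i$.
Cauchy's estimate on discs of radius $\frac18$ bounds the integrand by
$64\sqrt2\,\|F\psi\|\|F'\psi\|$. For $j=l$, the symmetry of $f$ gives
\[
\Re\,c_{j,j}(F,F')=\tfrac12\big(f(sa_j)+f(-sa_j)\big)-f(0)\,,
\]
and $|f''|\leq32\sqrt2\,\|F\psi\|\|F'\psi\|$ on $[-\frac14,\frac14]$. This
proves \eqref{eq:cbound}, and with \eqref{eq:pair} also (b).

For (c) abbreviate $I:=I(U)$, $\theta:=\theta(U)$ and $G:=G_U$. Expand
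\[
F^2=\sum_iF_{D_i}^2+2\sum_{i\leq i'}F_{D_i}F_{D_{i'+1}}\,,
\]
insert \eqref{eq:pair} and \eqref{eq:tele}, and sum over $i\leq j$ and
$i'\geq l$ first. This gives
\[
\delta(F^2)=2\sum_{j\leq l}\Re\,c_{j,l}\big(F_{Y_j},F_{Y_l^c}\big)\,.
\]
Only $j,l\in I$ contribute, so \eqref{eq:cbound} applies and
\[
|\delta(F^2)|\leq100\sum_{j,l\in I}a_ja_l\,
\big\langle F_{Y_j}^2+F_{Y_l^c}^2\big\rangle=100\,\theta\,\langle G(F)\rangle\,.
\]
Next we apply this inequality to $F_{Y_j}$ and $F_{Y_j^c}$, which are again
one-body sums on $U$. Apart from the factor $a_i$, the $i$th summand of
$G(F_{Y_j})$ equals $F_{Y_j}^2$ for $i\geq j$ and
$F_{Y_i}^2+(F_{Y_j}-F_{Y_i})^2$ for $i<j$. In both cases it is at most
$3F_{Y_i}^2+2F_{Y_j}^2$. The same holds for the complements. Hence
\[
G(F_{Y_j})+G(F_{Y_j^c})\leq3\,G(F)+2\theta\big(F_{Y_j}^2+F_{Y_j^c}^2\big)\,.
\]
Multiplying by $a_j$ and summing over $j\in I$, we obtain
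\[
|\delta(G(F))|\leq500\,\theta^2\langle G(F)\rangle
\leq\tfrac12\langle G(F)\rangle\,.\qedhere
\]
\end{proof}

\subsection{The modified Hamiltonian}

\begin{proof}[Proof of Proposition~\ref{prop:energy}]
In this proof $C$ is independent of $K$, while $C_K$ may depend on $K$. We
take $K$ so large that $cR\leq\frac1{40}$.

\medskip\noindent\emph{Step 1: centring.}
Subtract from each one-site operator in each $F_n$ its expectation in
$\Omega$, and call the result $F_n$ again. The one-site operators now have
norm at most two, and
\[
H=H_0+H_{\rm site}+\sum_n\lambda_nF_n^2\,,
\]
where $H_{\rm site}$ is a sum of one-site terms. By Lemma~\ref{lem:var1},
\begin{equation}\label{eq:fluct}
\big\langle(F_n)_Y^2\big\rangle_\Omega\leq Cr_n^2
\qquad\text{for all $n$ and all }Y\subset\Z^2.
\end{equation}

\medskip\noindent\emph{Step 2: splitting the boxes that cross too many cuts.}
Call $n$ \emph{narrow} if $r_n\leq\max\{\ell,\operatorname{dist}(Q_n,0)\}$,
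and \emph{wide} otherwise. For narrow $n$ we have $|I(Q_n)|\leq r_n$, and
$d_j\geq r_n$ for all $j\in I(Q_n)$. Thus $\theta(Q_n)\leq cR$ by
\eqref{eq:weights}.

Let $N$ be the least integer with $2^N\geq1+KR$, so that $d_m\leq2^N\ell$.
Partition $\Z^2$ into the zones
\begin{gather*}
\Gamma_0:=\{|x|\leq\ell\}\,,\qquad\Gamma_{N+1}:=\{|x|>2^N\ell\}\,,\\
\Gamma_i:=\{2^{i-1}\ell<|x|\leq2^i\ell\}\qquad(1\leq i\leq N).
\end{gather*}
We have $I(\Gamma_0)=I(\Gamma_{N+1})=\emptyset$. For $1\leq i\leq N$, the set
$I(\Gamma_i)$ has at most $2^{i-1}\ell$ elements $j$, and each satisfies
$d_j\geq2^{i-1}\ell$. Hence $\theta(\Gamma_i)\leq cR$ for all $i$. Let $H_1$
be obtained from $H$ by replacing each wide term by the right-hand side of
\[
\lambda_nF_n^2\leq(N+2)\,|\lambda_n|\sum_{i=0}^{N+1}(F_n)_{\Gamma_i}^2\,.
\]
Then
\[
H\leq H_1=H_0+H_{\rm site}+\sum_{\omega}\mu_\omega F_\omega^2\,,
\]
where $\omega$ runs over the narrow indices $n$ and the pairs $(n,i)$ with $n$
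wide. Each $F_\omega$ is a one-body sum on a set $U_\omega$, equal to $Q_n$ or
$Q_n\cap\Gamma_i$, with $\theta(U_\omega)\leq\frac1{40}$. We define
\[
G:=200\sum_\omega|\mu_\omega|\,\theta(U_\omega)\,G_{U_\omega}(F_\omega)\geq0
\,,\qquad H':=H_1+G\,.
\]
In $H'$ each $\lambda_nF_n^2$ has been replaced by a linear combination of
squares of restrictions of $F_n$, with coefficients of total modulus at most
$C_K|\lambda_n|$. This gives (i) once $K$ is fixed.

\medskip\noindent\emph{Step 3: the expectation of $H'-H$ in $\Omega$.}
A wide box of side $r$ has $r>\ell$ and lies in $\{|x|\leq2r\}$. By
\eqref{eq:count},
\[
\sum_{n\ \rm wide}|\lambda_n|\,r_n^2\leq25J\sum_{r>\ell}r^{-\beta}
\leq C\ell^{-\beta}\,.
\]
In view of \eqref{eq:fluct}, the wide terms therefore contribute at most
$C_K\ell^{-\beta}$ to $\langle H_1-H\rangle_\Omega+\langle G\rangle_\Omega$.

A narrow term contributes at most $C|\lambda_n|\theta(Q_n)^2r_n^2$ to
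$\langle G\rangle_\Omega$. By the Cauchy--Schwarz inequality,
$\theta(Q_n)^2\leq r_n\sum_{j\in I(Q_n)}a_j^2$. A narrow box of side $r$ with
$j\in I(Q_n)$ has $r\leq d_j$. So by \eqref{eq:cross} these boxes have total
weight at most $Cr^{-\alpha}d_j/r$. Using \eqref{eq:weights} we find
\[
\sum_{n\ \rm narrow}|\lambda_n|\,\theta(Q_n)^2\,r_n^2
\leq C\sum_rr^{2-\alpha}\sum_jd_ja_j^2\leq Cc\,.
\]
By the variational principle, the ground state energy $E'$ of $H'$ satisfies
\begin{equation}\label{eq:Eprime}
E'\leq\langle H'\rangle_\Omega\leq E+Cc+C_K\ell^{-\beta}\,.
\end{equation}

\medskip\noindent\emph{Step 4: the energy of a filtered state.}
Let $\Phi$ be a ground state of $H'$, let $\psi$ be as in (iii), and put
$M:=M_s(\tau)$. Then $MH'M^{-1}\psi=E'\psi$, and therefore
\[
E'=\langle H_1\rangle_\psi+\langle G\rangle_\psi+\delta(H')\,.
\]
By Lemma~\ref{lem:delta}\,(a), $\delta(H_{\rm site})=0$. A set $Z$ of diameter
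at most $R$ lies in one shell or in the union of two consecutive shells $D_j$
and $D_{j+1}$. At most $Cd_j$ such sets meet both of these shells. For each of
them, $h_Z$ is a sum of at most $C$ products of self-adjoint operators of norm
at most $C$ in the two shells. Thus Lemma~\ref{lem:delta}\,(b) gives
\[
|\delta(H_0)|\leq C\sum_jd_ja_j^2\leq Cc\,.
\]
Finally, by Lemma~\ref{lem:delta}\,(c) and the definition of $G$,
\[
\sum_\omega|\mu_\omega|\,|\delta(F_\omega^2)|
\leq\tfrac12\langle G\rangle_\psi\,,\qquad
|\delta(G)|\leq\tfrac12\langle G\rangle_\psi\,.
\]
The unknown quantity $\langle G\rangle_\psi$ cancels, and we are left with
$E'\geq\langle H_1\rangle_\psi-Cc\geq\langle H\rangle_\psi-Cc$. Together with
\eqref{eq:Eprime} this gives
\begin{equation}\label{eq:Epsi}
\langle H\rangle_\psi\leq E+Cc+C_K\ell^{-\beta}\,.
\end{equation}
Now fix $K$ and then $\ell_0$ so that, for $\ell\geq\ell_0$, the right-hand
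sides of \eqref{eq:Eprime} and \eqref{eq:Epsi} are at most $E+\gamma/16$. Then
(iii) follows from \eqref{eq:Epsi} and (A2). Since $H'\geq H$, the second
eigenvalue of $H'$, counted with multiplicity, is at least $E+\gamma$. This
proves (ii).
\end{proof}

\subsection{Proof of the screening theorem}

We follow the plan of \cite[Section~3]{O} and compare two bounds on the
largest norm of a filtered vector. The lower bound comes from fixing a vector
in the central box. We use filters that are bounded above and below. This
allows us to tolerate the distance between $\Phi$ and $\Omega$, which is small
but does not tend to zero with $\ell$.

\begin{proof}[Proof of Theorem~\ref{thm:screen}]
Let $K$ be as in Proposition~\ref{prop:energy} and $k:=2(1+KR)+1$. After a
translation we have $0\in X$, and hence
$X\subset Y_1\subset\cdots\subset Y_m\subset X^+$. The left-hand side of the
claim is at most $\ell^2\log q$, so we may assume that $\ell$ exceeds any
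given constant. Let $H'$ and $\Phi$ be given by
Proposition~\ref{prop:energy}, and put
\[
t:=\ell^{\,2-\beta/4}\,,\qquad u:=S(X^+)-S(X^+\setminus X)-6t\,.
\]
We may assume that $u>0$. By \eqref{eq:ssa},
\begin{equation}\label{eq:u}
u\leq S(Y_j)-S(Y_j\setminus X)-6t\qquad\text{for }j=1,\ldots,m.
\end{equation}

\medskip\noindent\emph{Step 1: typical subspaces.}
Let $Y$ be one of the sets $X$, $Y_j$, $Y_j\setminus X$, and let
$\Psi\in\{\Omega,\Phi\}$. We apply Lemma~\ref{lem:var2} to $H$ or $H'$,
respectively, and estimate each factor by its operator norm. The finite-range
terms that couple $Y$ to its complement contribute $C\ell$. The coupling part
of the square $F^2$ of a normalised one-body sum on a box of side $r$ is
$2F_YF_{Y^c}$, and $\|F_Y\|\|F_{Y^c}\|\leq C\min\{r,\ell\}^2r^2$. It vanishes
unless the box crosses the boundary of $X$ or of $Y_j$. By \eqref{eq:cross},
\[
\mathcal V_\Psi(Y)\leq C\ell+C\sum_{r\leq\ell}\frac{\ell}{r}\,r^{4-\alpha}
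+C\sum_{r>\ell}\ell^2r^{2-\alpha}\leq C\ell^{\,2-\beta}\,.
\]
Let $P^\Psi_Y$ be the spectral projection of the reduced state of $\Psi$ on
$Y$ for the interval $[\E^{-S_\Psi(Y)-t},\E^{-S_\Psi(Y)+t}]$. Its rank is at
most $\E^{S_\Psi(Y)+t}$. By Chebyshev's inequality,
\[
\|(1-P_Y^\Psi)\Psi\|\leq\varepsilon:=C\ell^{-1-\beta/4}\,.
\]
Since $m=K\ell$, we may assume $(m+1)\varepsilon\leq\frac1{10}$ and $t\geq10$.
Splitting $\Psi$ by means of $P^\Psi_Y$, we see that every orthogonal
projection $\Pi\in\A_Y$ satisfies
\begin{equation}\label{eq:rank}
\|\Pi\Psi\|\leq\big(\E^{-S_\Psi(Y)+t}\rank\Pi\big)^{1/2}+\varepsilon\,.
\end{equation}
Proposition~\ref{prop:energy}\,(iii) gives
$\|P_Y^\Omega\Phi\|\geq\frac{\sqrt{15}}4(1-\varepsilon)-\frac14
\geq\frac12+\varepsilon$. So \eqref{eq:rank} with $\Psi=\Phi$ and
$\Pi=P^\Omega_Y$ yields $S_\Phi(Y)\leq S(Y)+3t$. Consequently
\begin{equation}\label{eq:rankPhi}
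\rank P_Y^\Phi\leq\E^{S(Y)+4t}\,.
\end{equation}

\medskip\noindent\emph{Step 2: maximisers are adapted.}
Consider the compact sets of filters
\[
\mathcal T_j:=\big\{\tau_j\in\A_{Y_j}:\ 1\leq\tau_j\leq\E^u,\ \
\tr(\tau_j-1)\leq\E^{S(Y_j)-2t}\big\}
\]
and, for $s\in[0,1]$, the function
\[
\mathcal N(s):=\max\big\{\log\|M_s(\tau)\Phi\|:\
\tau\in\mathcal T_1\times\cdots\times\mathcal T_m\big\}\,.
\]
Let $s>0$ and let $\tau$ be a maximiser. Let $\psi$ be the normalisation of
$M_s(\tau)\Phi$, with reduced states $\rho_j$, and put $L_j:=\tau_j^{sa_j}$.
We show by downward induction on $j$ that $\tau_j$ is adapted to $\psi$.

Suppose that this holds for all indices larger than $j$. Vary $\tau_j$ along
a differentiable curve in $\mathcal T_j$. By \eqref{eq:peel} for those
indices, the derivative of $\log\|M_s(\tau)\Phi\|$ is
\begin{equation}\label{eq:first}
\Re\,\big\langle L_m\cdots L_{j+1}\,\dot L_jL_j^{-1}\,
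L_{j+1}^{-1}\cdots L_m^{-1}\big\rangle_\psi
=\Re\tr\big(\rho_j\dot L_jL_j^{-1}\big)\,.
\end{equation}
The set $\mathcal T_j$ is invariant under unitary conjugation. So we may take
$\dot L_j=\I[O,L_j]$ for any self-adjoint $O\in\A_{Y_j}$, and then
\eqref{eq:first} must vanish. This means $\Im\tr(L_j^{-1}\rho_jL_jO)=0$ for
all such $O$. Hence $L_j^{-1}\rho_jL_j$ is self-adjoint, so that $\rho_j$
commutes with $L_j^2$ and with $\tau_j$.

Choose a joint eigenbasis, and suppose that $\nu_i>\nu_{i'}$. Lowering $\nu_i$
and raising $\nu_{i'}$ by the same small amount keeps $\tau_j$ in
$\mathcal T_j$. For this one-sided variation \eqref{eq:first} equals
$sa_j(p_{i'}/\nu_{i'}-p_i/\nu_i)$, and it cannot be positive. This is
\eqref{eq:adapted}.

\medskip\noindent\emph{Step 3: the upper bound.}
As a maximum of uniformly Lipschitz functions, $\mathcal N$ is Lipschitz, and
$\mathcal N(0)=0$. At a point $s\in(0,1)$ where it is differentiable, its
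derivative equals the partial derivative in $s$ at any maximiser. By
\eqref{eq:first},
\[
\mathcal N'(s)=\sum_ja_j\tr(\rho_j\log\tau_j)\,.
\]
Let $\Pi_j$ be the spectral projection of $\tau_j$ for $(2,\infty)$. Then
$\log\tau_j\leq\log2+u\,\Pi_j$ and
$\rank\Pi_j\leq\tr(\tau_j-1)\leq\E^{S(Y_j)-2t}$. By Step~2,
Proposition~\ref{prop:energy}\,(iii) applies to $\psi$. Together with
\eqref{eq:rank} it gives
\[
\|\Pi_j\psi\|\leq\|\Pi_j\Omega\|+\tfrac14
\leq\E^{-t/2}+\varepsilon+\tfrac14\leq\tfrac12\,.
\]
Since $\sum_ja_j=2$, integration over $s$ yields
\begin{equation}\label{eq:upper}
\mathcal N(1)\leq2\log2+\tfrac12u\,.
\end{equation}

\medskip\noindent\emph{Step 4: the lower bound.}
Let $P_j:=P^\Phi_{Y_j\setminus X}$ and define the contractions
\[
T_j:=P_j+\E^{-a_ju}(1-P_j)\,,\qquad T:=T_m\cdots T_1\,.
\]
Then $\|T\Phi-\Phi\|\leq\sum_j\|(T_j-1)\Phi\|\leq m\varepsilon$, and hence
$\|P^\Phi_XT\Phi\|\geq\frac12$. Decompose $P_X^\Phi$ into mutually orthogonal
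rank-one projections in $\A_X$. By \eqref{eq:rankPhi} one of them, say $\pi$,
satisfies
\[
\|\pi T\Phi\|^2\geq\tfrac14\,\E^{-S(X)-4t}\,.
\]
Put $\tau_j:=1+(\E^u-1)\,\pi P_j$. By \eqref{eq:rankPhi} and \eqref{eq:u},
\[
\tr(\tau_j-1)\leq\E^{u+S(Y_j\setminus X)+4t}\leq\E^{S(Y_j)-2t}\,,
\]
so that $\tau_j\in\mathcal T_j$. The projection $\pi$ commutes with all
$\tau_j$ and $T_j$, and $\pi\tau_j^{a_j}=\E^{a_ju}\pi T_j$. Thus
$\pi M_1(\tau)=\E^{2u}\pi T$, and
\begin{equation}\label{eq:lower}
\mathcal N(1)\geq\log\|\pi M_1(\tau)\Phi\|
\geq2u-\tfrac12S(X)-2t-\log2\,.
\end{equation}

Comparing \eqref{eq:upper} with \eqref{eq:lower} gives
$u\leq\frac13S(X)+2t$. By the definition of $u$ we conclude that
$S(X^+)-S(X^+\setminus X)\leq\frac13S(X)+8t$.
\end{proof}

\appendix
\section*{Appendices}

\section{Proof of Lemma~\ref{lem:examples}}\label{app:examples}

For each power of two $r$, tile $\Z^2$ by boxes $T$ of side $r$. For each tile
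choose a box $T'$ of side $8r$ containing all sites within distance $2r$ of
$T$. Every site lies in a bounded number of the boxes $T'$.

In both cases we reduce the interaction to sums
$\sum_r\sum_{x,y}w_r(x,y)\,o_xo'_y$, where the real kernel $w_r$ vanishes for
$x=y$ and for $|x-y|>2r$. We then show that for every tile
\begin{equation}\label{eq:factor}
w_r(x,y)=\sum_ib_i\,g_i(x)\,g_i'(y)\quad\text{on }T\times T',\qquad
\sum_i|b_i|\leq Cr^{-\alpha}\,,
\end{equation}
with real numbers $b_i$ and real functions $g_i,g_i'$ bounded by one. This
suffices. Indeed, let $F_i:=\sum_{x\in T}g_i(x)o_x$ and
$F_i':=\sum_{y\in T'}g_i'(y)o_y'$, with all sums restricted to $\Lambda$. Since
$w_r$ vanishes on the diagonal,
\begin{align*}
\sum_{x\in T}\sum_yw_r(x,y)\,o_xo'_y
&=\sum_i\frac{b_i}2\,(F_iF_i'+F_i'F_i)\\
&=\sum_ib_i\Big[\Big(\frac{F_i+F_i'}2\Big)^2-\Big(\frac{F_i-F_i'}2\Big)^2\Big],
\end{align*}
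and $\frac12(F_i\pm F_i')$ are normalised one-body sums on $T'$.

\medskip
(a) Let $\zeta$ be a smooth real function on $\R^2$ with $\zeta(z)=1$ for
$|z|\leq1$ and $\zeta(z)=0$ for $|z|\geq2$. Set
$v_r(z):=w(z)\big(\zeta(z/r)-\zeta(2z/r)\big)$ and $w_r(x,y):=v_r(x-y)$. Then
$\sum_rv_r(z)=w(z)$ for $|z|\geq1$. The function $v_r$ is supported in
$r/2\leq|z|\leq2r$ and satisfies
$|\partial^\mu v_r|\leq Cr^{-\alpha-|\mu|}$ for $|\mu|\leq3$. Its Fourier
coefficients on $[-8r,8r]^2$ are therefore bounded by
$Cr^{-\alpha}(1+|\xi|)^{-3}$, $\xi\in\Z^2$, which is summable in $\xi$. For
$x\in T$ and $y\in T'$ the difference $x-y$ lies in this square. The real
Fourier series and the addition theorems for sine and cosine give
\eqref{eq:factor}.

\medskip
(b) Expand each $h_{xy}$ in products of a fixed basis of self-adjoint one-site
operators of norm one. This reduces the claim to finitely many sums
$\sum_{x\neq y}w(x,y)\,o_xo'_y$ with real kernels satisfying
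$|w(x,y)|\leq C|x-y|^{-\alpha'}$. Let $w_r$ be the restriction of $w$ to
$r\leq|x-y|<2r$. Take independent uniform random signs $g'(y)$, $y\in T'$, and
put $\tilde g(x):=\sum_yw_r(x,y)g'(y)$ for $x\in T$. Then
$w_r(x,y)=\mathbb E[\tilde g(x)g'(y)]$. Since
$\sum_yw_r(x,y)^2\leq Cr^{2-2\alpha'}$, Hoeffding's inequality and a union
bound over $T$ give
\[
\mathbb E\max_{x\in T}|\tilde g(x)|\leq Cr^{1-\alpha'}\sqrt{\log(2r)}
\leq Cr^{-\alpha}\,.
\]
Dividing each non-zero $\tilde g$ by its maximum modulus, we obtain
\eqref{eq:factor} with one term for each choice of the signs. \qed

\section{Two variance bounds}\label{app:var}

If $\Psi$ is the non-degenerate ground state of a self-adjoint operator
$\tilde H$ with energy $\tilde E$ and gap $\tilde\gamma$, then every
self-adjoint $B$ satisfies
\begin{equation}\label{eq:poincare}
\tilde\gamma\,\big(\langle B^2\rangle_\Psi-\langle B\rangle_\Psi^2\big)
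\leq\langle B(\tilde H-\tilde E)B\rangle_\Psi
=-\tfrac12\big\langle[B,[B,\tilde H]]\big\rangle_\Psi\,.
\end{equation}
Our first application of this inequality is well known, see \cite{KAAV}.

\begin{lemma}\label{lem:var1}
Assume (A1) and (A2). Every normalised one-body sum $F$ on a finite set $U$
satisfies $\langle F^2\rangle_\Omega-\langle F\rangle_\Omega^2\leq C|U|$.
\end{lemma}

\begin{proof}
After expanding the squares in $W$, the operator $H$ is a sum of terms $h$
acting on at most $(R+1)^2$ sites each. The norms of the terms acting on a
given site add up to at most $C+2J\sum_rr^{2-\alpha}\leq C$. The double
commutator $[F,[F,h]]$ vanishes unless $h$ acts on a site of $U$, and it has
norm at most $C\|h\|$. Now use \eqref{eq:poincare}.
\end{proof}

The second application is a simple form of the bounds on the width of the
entanglement spectrum in \cite{AHS} and \cite{O}.

\begin{lemma}\label{lem:var2}
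Let $\tilde H$, $\Psi$ and $\tilde\gamma$ be as above. Suppose that
$\tilde H=O+O'+\sum_nB_nB_n'$ with self-adjoint $O,B_n\in\A_Y$ and
$O',B_n'\in\A_{Y^c}$. Then
\[
\mathcal V_\Psi(Y)\leq\frac4{\tilde\gamma}\sum_n\|B_n\Psi\|\,\|B_n'\Psi\|\,.
\]
\end{lemma}

\begin{proof}
Let $\Psi=\sum_i\sqrt{p_i}\,e_i\otimes e_i'$ be a Schmidt decomposition with
$p_i>0$. We apply \eqref{eq:poincare} to
$B:=-\sum_i\log p_i\,|e_i\rangle\langle e_i|\in\A_Y$, whose variance is
$\mathcal V_\Psi(Y)$. Since $B$ commutes with $O'$ and with the reduced state
on $Y$, neither $O$ nor $O'$ contributes. For the other terms,
\[
\big\langle[B,[B,B_nB_n']]\big\rangle_\Psi
=\sum_{i,i'}\sqrt{p_ip_{i'}}\,\log^2(p_i/p_{i'})\,(B_n)_{ii'}(B_n')_{ii'}\,.
\]
The inequality $v^2\leq2\cosh v$ with $v=\frac12\log(p_i/p_{i'})$ gives
$\sqrt{p_ip_{i'}}\log^2(p_i/p_{i'})\leq4(p_i+p_{i'})$. By the Cauchy--Schwarz
inequality the sum has modulus at most $8\|B_n\Psi\|\|B_n'\Psi\|$.
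\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mps}]
Let $Y$ be an initial segment of $\Lambda$. Then $|\partial Y|\leq CL$, and
Theorem~\ref{thm:main} gives $S(Y)\leq CL^{2-\kappa}$. Centre the $F_n$ as in
Step~1 of the proof of Proposition~\ref{prop:energy}. The boundary of $Y$
consists of at most six straight segments. By \eqref{eq:count}, the boxes of
side $r$ that cross it have total weight at most $Cr^{-\alpha}(1+L/r)$. Hence
Lemma~\ref{lem:var2} and \eqref{eq:fluct} give
\[
\mathcal V_\Omega(Y)\leq CL+C\sum_r(1+L/r)\,r^{2-\alpha}\leq CL\,.
\]
By Chebyshev's inequality, for any $t>0$ the Schmidt probabilities smaller
than $\E^{-S(Y)-t}$ have total weight at most $CL/t^2$. At most
$\E^{S(Y)+t}$ others remain. By \cite[Lemma~1]{VC}, for every $\chi$ there is
a matrix product vector of bond dimension $\chi$ whose squared distance from
$\Omega$ is at most twice the sum, over all cuts, of the Schmidt weight beyond
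the $\chi$ largest probabilities. There are fewer than $L^2$ cuts, so the
choice $t=CL^{3/2}/\eta$ proves the claim.
\end{proof}

\end{document}
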